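\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathfrak n}
\newcommand{\X}{\mathcal X}
\newcommand{\hW}{\widehat W}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\title{Parabolic subgroups of spherical type and the\\
asymptotic dimension of Artin-Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

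\begin{document}
\maketitle

\begin{abstract}
We prove that every Artin-Tits group of finite rank has finite asymptotic dimension, and hence is exact. To do so, we make the group act on a building in such a way that a subgroup has a fixed point if and only if it lies in a parabolic subgroup of spherical type.
\end{abstract}

\section{Introduction}

Fix a finite set $S$ and, for distinct $s,t\in S$, a number $m_{s,t}=m_{t,s}\in\{2,3,\dots,\infty\}$; put $m_{s,s}=1$. These data define the \emph{Artin-Tits group}
\[
A_S=\Big\langle\, S\ \Big|\ \underbrace{sts\cdots}_{m_{s,t}}=\underbrace{tst\cdots}_{m_{s,t}}\quad (s\ne t,\ m_{s,t}<\infty)\,\Big\rangle
\]
and the \emph{Coxeter group} $W=W_S$, its quotient by the squares of the generators. For $T\subset S$, the subgroup $A_T$ generated by $T$ is the Artin-Tits group on $T$ \cite{vdL}, and its conjugates are called \emph{parabolic subgroups}. If $W_T$ is finite, we call $T$ \emph{spherical} and say that these subgroups have \emph{spherical type}.

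Groups of spherical type are governed by Garside theory \cite{BS,Del72}, and a great deal is known about their parabolic subgroups; see for instance \cite{CGGW,CCC}. It is usually hard to carry information from these groups to an arbitrary $A_S$. In this paper we do so for a basic invariant of large-scale geometry.

Following Gromov \cite{Gro}, a metric space $Y$ has \emph{asymptotic dimension} at most $n$, written $\asdim Y\le n$, if for each $r$ it can be covered by $n+1$ families of uniformly bounded sets, so that distinct sets of the same family are at distance more than $r$. Finitely generated groups carry a left-invariant word metric.

The model case is the braid group, whose asymptotic dimension was shown to be finite by Bell and Fujiwara \cite{BF}. They also treated the types $B_n$, $\widetilde A_n$ and $\widetilde C_n$. Finiteness is known as well for the Artin-Tits groups which embed in a mapping class group \cite{BBF}, for those which are both of large and of hyperbolic type \cite{HMS,BHS}, and for amalgams of such groups \cite{BD01}. The weaker property of exactness was established in type FC by Guentner and Niblo \cite{GN}, and for two-dimensional groups of hyperbolic type by Horbez and Huang \cite{HH}. To our knowledge, both questions were open in general.

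Our main result answers them. Its statement involves a Coxeter group $\hW$ of finite rank, constructed in Section~\ref{s:rep}, which equals $W$ when all labels lie in $\{2,3,\infty\}$. Recall that Coxeter groups of finite rank have finite asymptotic dimension \cite{DJ}.

\begin{theorem}\label{main}
Every Artin-Tits group $A_S$ has finite asymptotic dimension. More precisely:
\begin{itemize}
\item[(1)] if $S$ is spherical, then $\asdim A_S$ is at most the number of reflections of $\hW$;
\item[(2)] in general, $\asdim A_S\le \asdim\hW+\max\{\asdim A_T : T\subset S\text{ spherical}\}$.
\end{itemize}
\end{theorem}

By \cite{HR,Oza,Hig}, this has the following consequences.

\begin{corollary}
Every Artin-Tits group has Yu's property A. Therefore its reduced $C^*$-algebra is exact, it embeds coarsely in a Hilbert space, and it satisfies the Novikov conjecture.
\end{corollary}

For braids, the proof in \cite{BF} comes from the theory of mapping class groups. Here we have no surface at our disposal, and we use a building instead. The following statement is the core of the paper.

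\begin{theorem}\label{building}
The group $A_S$ acts by type-preserving automorphisms on a building of type $\hW$, in such a way that a subgroup stabilizes a spherical residue if and only if it is contained in a parabolic subgroup of spherical type.
\end{theorem}

The building is that of a Kac-Moody group over a large function field, and $A_S$ acts non-trivially on the field itself. The action on the field is not new in substance. It is a commutative form of the braid symmetries of Kashiwara, Kim, Oh and Park \cite{KKOP}, and is akin to the actions on sequences of flags in \cite{Del97,Fra}. To control stabilizers, we filter the field by layers and lower paths with respect to a well-ordered height read off the top layer. This strategy is borrowed from OpenAI's work on the $K(\pi,1)$ conjecture and on intersections of parabolic subgroups \cite{OAa,OAb}, where the layers come from a categorical action. Our heights are different: they are support functions of polytopes, modelled on those of \cite{BKT}. The proofs of Theorems~\ref{main} and~\ref{building} use no result of these six papers.

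Section~\ref{s:rep} constructs the action and Section~\ref{s:heights} studies heights. In Section~\ref{s:star} we isolate a condition, Property~$\star$, which reduces the problem to the spherical case, and we show that it always holds. Section~\ref{s:proof} completes the proof of Theorem~\ref{main}.

\section{Garside elements and a semilinear representation}\label{s:rep}

Write $A=A_S$, let $A_T^+$ be the submonoid generated by $T$, and write $g\preccurlyeq g'$ if $g^{-1}g'\in A_S^+$. Paths and connectedness in $A$ refer to the Cayley graph, with edges $\{g,gs\}$.

Let $T$ be spherical. The \emph{Garside element} $\Delta_T\in A_T^+$ is the lift of any reduced word for the longest element $w_T$ of $W_T$. It is the least common multiple of $T$ for the prefix order on $A_T$, and every finite subset of $A_T$ lies between $\Delta_T^{-n}$ and $\Delta_T^n$ for some $n$ \cite{BS,Del72}.

\begin{definition}
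A subset $L\subset A$ is \emph{saturated} if, for all $g\in A$, all $s\in S$ and all spherical $T\neq\emptyset$,
\[
gs\in L\ \Longrightarrow\ g\in L,\qquad\qquad gT\subset L\ \Longrightarrow\ g\Delta_T\in L .
\]
\end{definition}

\begin{lemma}\label{directed}
Let $L$ be saturated, let $T$ be spherical, and let $g_1,g_2\in L$ satisfy $g_1A_T=g_2A_T$. Then $L\cap g_1A_T^+\cap g_2A_T^+\ne\emptyset$. In particular, $L\cap g_1A_T$ is connected.
\end{lemma}

\begin{proof}
Choose a finite interval $[g_0,g_0\Delta_T^n]$ of the coset which contains $g_1$ and $g_2$, and let $P$ be its intersection with $L$. If $gs,gt\in P$ with $g\in P$ and $s,t\in T$, then $g\Delta_{\{s,t\}}\in P$. By Newman's diamond lemma, $P$ has a unique maximal element.
\end{proof}

\textbf{The Tits cone.} Put $b_{s,t}=-2\cos(\pi/m_{s,t})$ and $\alpha_s^\vee=(b_{s,t})_{t\in S}$. The group $W$ acts on $\R^S$ by $s\theta=\theta-\theta_s\alpha_s^\vee$. Let $D=\R_{\ge0}^S$ and $\rho=(1,\dots,1)$, and for $y\in D$ let $T(y)=\{s: y_s=0\}$. We use the following facts \cite[Chap.~V, \S4]{Bou}. The set $WD$ is a convex cone with strict fundamental domain $D$. The stabilizer of $y\in D$ is $W_{T(y)}$. The chamber $wD$ lies in $\{\theta_s\ge0\}$ if $\ell(sw)>\ell(w)$, and in $\{\theta_s\le0\}$ otherwise.

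\textbf{Unfolding.} We pass to an integral Cartan matrix by a known device (compare \cite{Cri,HL}). Let $Y=\prod_e\{1,\dots,m_e-1\}$, where $e$ runs over the pairs $\{s,t\}$ with $4\le m_e=m_{s,t}<\infty$. Put $I=S\times Y$, $I_s=\{s\}\times Y$ and $I_T=T\times Y$. For $i=(s,a)$ and $j=(t,a')$, define $c_{i,j}$ to be
\begin{itemize}
\item $b_{s,t}$, if $m_{s,t}\in\{1,3,\infty\}$ and $a=a'$;
\item $-1$, if $4\le m_{s,t}<\infty$ and $a,a'$ differ only in the coordinate $\{s,t\}$, where they differ by one;
\item $0$, otherwise.
\end{itemize}
This is a symmetric generalized Cartan matrix, and $\hW$ is its Weyl group. The positive algebraic numbers $d_{(s,a)}=\prod_e\sin(\pi a_e/m_e)$ satisfy
\begin{equation}\label{pf}
\sum_{i\in I_s}c_{i,j}d_i=b_{s,t}d_j\qquad(j\in I_t).
\end{equation}
The simple reflections indexed by $I_s$ commute; let $r_s$ be their product. By \eqref{pf}, the injection $\iota:\R^S\to\R^I$ given by $\iota(\theta)_i=d_i\theta_s$ for $i\in I_s$ satisfies $\iota(s\theta)=r_s\iota(\theta)$.

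Since $\iota$ preserves the signs of coordinates, the substitution $s\mapsto r_s$ takes reduced words to reduced words. If $T$ is spherical, then $\iota(w_T\rho)$ is negative on $I_T$. Hence $\hW_{I_T}$ is finite and $w_T$ is sent to its longest element. Conversely, if $\hW_{I_T}$ is finite, then so is the orbit $W_T\rho$, and $T$ is spherical.

Let $Q^+$ be the free commutative monoid on the simple roots $\alpha_i$ ($i\in I$), with the form $(\alpha_i,\alpha_j)=c_{i,j}$. Let $Q_s^+$ be the submonoid generated by the $\alpha_i$ with $i\in I_s$. We regard $\beta=\sum\beta_i\alpha_i$ as the linear form $\beta(\theta)=\sum\beta_i\iota(\theta)_i$ on $\R^S$. Then
\begin{equation}\label{forms}
(r_s\beta)(\theta)=\beta(s\theta),\qquad \beta(\alpha_s^\vee)=\sum_{i\in I_s}d_i\,(\beta,\alpha_i).
\end{equation}

\textbf{The action.} We refer to \cite{Kac,Kum} for Kac-Moody theory. Let $\mathfrak g$ be the complex Kac-Moody algebra of $(c_{i,j})$, with Chevalley generators $e_i,f_i$, Borel subalgebra $\mathfrak b$ and positive part $\n$. Let $\omega$ be the Chevalley involution, so that $\omega(e_i)=-f_i$. Fix an irreducible highest weight module $V$ whose highest weight is integral, dominant and regular. Let $U$ be the pro-unipotent group of the completion of $\n$; its coordinate ring $\C[U]$ is a polynomial ring.

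For spherical $T$, let $G_T$ be the simply connected semisimple group with simple roots indexed by $I_T$. We have $\n=\n_T\oplus\n^T$, where $\n_T$ collects the roots supported in $I_T$ and $\n^T$ the other positive roots. Correspondingly,
\[
U=U_T\ltimes U^T\ \subset\ G_T\ltimes U^T ,
\]
and we let $\pi_T:U\to U_T$ be the projection. Let $n_T\in G_T$ be the product of the elements $\exp(-e_i)\exp(f_i)\exp(-e_i)$ along a reduced word for the longest element of $\hW_{I_T}$. It does not depend on the word, it is fixed by $\omega$, and conjugation by it exchanges $U_T$ and $\omega(U_T)$. We abbreviate $\{s\}$ to $s$ in all this notation.

Put $Z_T(u)=n_T\,\omega(\pi_Tu)\in U_Tn_T$. For a sequence $\mathbf u=(u_k)\in U^{\Z}$, define $\mathbf u'$ by
\begin{equation}\label{subst}
u'_k=Z_T(u_{k-1})\,u_k\,\omega(Z_T(u_k))^{-1}
=\big(n_T\,\omega(\pi_Tu_{k-1})\,n_T^{-1}\big)\big(n_T\,u_k(\pi_Tu_k)^{-1}n_T^{-1}\big).
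\end{equation}
The last two factors lie in $U_T$ and $U^T$ respectively. Thus $u_k'$ carries the same information as the pair $\big(\pi_Tu_{k-1},\,u_k(\pi_Tu_k)^{-1}\big)$, and $\mathbf u\mapsto\mathbf u'$ is a polynomial automorphism.

Let $K$ be the fraction field of $\bigotimes_{k\in\Z}\C[U]$, and let $V_K=V\otimes_\C K$. We view their elements as rational functions of $\mathbf u$, and set
\[
(\delta_Tf)(\mathbf u)=f(\mathbf u')\quad(f\in K),\qquad
(\delta_Tv)(\mathbf u)=Z_T(u_0)^{-1}v(\mathbf u')\quad(v\in V_K).
\]

\begin{lemma}
The assignment $s\mapsto\delta_s$ defines an action of $A$ on the field $K$ and a semilinear action on $V_K$. For spherical $T$, the element $\Delta_T$ acts as $\delta_T$.
\end{lemma}

\begin{proof}
It suffices to show that $\delta_{s_1}\cdots\delta_{s_n}=\delta_T$ for every reduced word $s_1\cdots s_n$ of $w_T$, as the case $|T|=2$ gives the defining relations. The composite sends $v$ to $Z_0^{-1}v(\mathbf u')$, where $u'_k=Z_{k-1}u_k\,\omega(Z_k)^{-1}$ for certain elements
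\[
Z_k\in U_{s_n}n_{s_n}\cdots U_{s_1}n_{s_1}\subset U_Tn_T .
\]
Write $Z_k=x_kn_T$ and project to $G_T$. We get
\[
x_{k-1}^{-1}\,\pi_T(u'_k)=n_T\,\pi_T(u_k)\,n_T^{-1}\,\omega(x_k)^{-1}.
\]
The left side lies in $U_T$ and the right side in $\omega(U_T)$, so both are trivial. Hence $Z_k=Z_T(u_k)$.
\end{proof}

Let $K_{\le k}$ be the field of functions of the $u_l$ with $l\le k$. For $\xi\in\n$, let $\partial_\xi^k$ be the derivation of $K$ given by $u_k\mapsto u_k\exp(\varepsilon\xi)$. By \eqref{subst}, the field $\Delta_TK_{\le k}$ consists of the functions in $K_{\le k}$ which are invariant under right multiplication of $u_k$ by $U_T$. That is,
\begin{equation}\label{fields}
\Delta_TK_{\le k}=\{f\in K_{\le k}:\ \partial^k_{e_i}f=0\text{ for all }i\in I_T\}.
\end{equation}

From now on, a \emph{subspace} is a non-zero finite-dimensional $K$-subspace $E\subset V_K$. Its \emph{entries} are the coordinates of its reduced echelon basis, with respect to a fixed ordered basis of $V$. We say that $E$ is \emph{defined over} a subfield $F\supset\C$ if it has a basis in $V\otimes F$, or equivalently if its entries lie in $F$. A $\C$-linear derivation of $K$ preserves $E$ if and only if it kills the entries of $E$. Put
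\[
E_g=g^{-1}E,\qquad L_k(E)=\{g\in A:\ E_g\text{ is defined over }K_{\le k}\}.
\]
These sets increase with $k$, they exhaust $A$, and they are invariant under left multiplication by $\Stab(E)$.

\begin{lemma}\label{saturated}
For $k\ge0$, the set $L_k(E)$ is saturated.
\end{lemma}

\begin{proof}
Each $s$ maps $V\otimes K_{\le k}$ into itself, which gives the first condition. Let $g\in L_k(E)$. By \eqref{fields}, we have $g\Delta_T\in L_k(E)$ if and only if $Z_T(u_0)E_g$ is preserved by $\partial^k_{e_i}$ for all $i\in I_T$. The operator $Z_T(u_0)^{-1}\circ\partial_{e_i}^k\circ Z_T(u_0)$ equals $\partial^k_{e_i}$ if $k\ge1$, and $\partial_{e_i}^0-f_i$ if $k=0$. It does not depend on $T$, and the second condition follows.
\end{proof}

\section{Heights}\label{s:heights}

In this section, $L$ is any non-empty saturated subset of $A$.

\begin{definition}
A \emph{weight system} on $L$ is a family $(\Pi_g)_{g\in L}$ of finite non-empty subsets of $Q^+$ such that, whenever $gs\in L$:
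\begin{itemize}
\item[(H1)] $\Pi_{gs}\subset r_s\Pi_g+Q_s^+$, and $\Pi_{gs}\subset r_s\Pi_g$ if moreover $gs^2\in L$;
\item[(H2)] for each $\gamma\in\Pi_g$, the set $\gamma+Q_s^+$ meets $\Pi_g\cap r_s\Pi_{gs}$;
\item[(H3)] if $\gamma\in\Pi_g$, $i\in I_s$ and $l$ is an integer with $0\le l\le(\gamma,\alpha_i)$, then $\gamma-l\alpha_i\in\Pi_g$.
\end{itemize}
\end{definition}

Fix weight systems $\Pi^1,\dots,\Pi^q$ and positive real numbers $\tau_1,\dots,\tau_q$. For $g\in L$, define convex functions on $\R^S$ by
\[
h_g^j(\theta)=\max_{\gamma\in\Pi^j_g}\gamma(\theta),\qquad h_g=\sum_{j=1}^q\tau_jh_g^j .
\]

\begin{lemma}\label{local}
\begin{itemize}
\item[(i)] If $gs\in L$ and $\theta_s\ge0$, then $h_{gs}(s\theta)=h_g(\theta)\le h_g(s\theta)$.
\item[(ii)] Let $gs^nt\in L$, where $n\ge1$ and $3\le m_{s,t}<\infty$. Suppose that $y_s=y_t=0$ and that $h_g$ is constant on $y+[-c,c]\,\alpha_s^\vee$ for some $c>0$. Then $h_g(y+\varepsilon\alpha_t^\vee)\le h_g(y)$ for all small $\varepsilon>0$.
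\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume $q=1$. Elements of $Q_s^+$ are non-negative at $\theta$ and non-positive at $s\theta$. So (H1) gives $h_{gs}(s\theta)\le h_g(\theta)$, and (H2) gives the reverse inequality. Given $\gamma\in\Pi_g$, the element $\gamma'=\gamma-\sum_{i\in I_s}\max\{0,(\gamma,\alpha_i)\}\alpha_i$ lies in $\Pi_g$ by (H3). As $r_s\gamma'\in\gamma+Q_s^+$, we have $\gamma(\theta)\le\gamma'(s\theta)$.

(ii) By convexity each $h^j_g$ is affine on the segment, and its slope is non-positive by (i). So each $h_g^j$ is constant there, and we may again assume $q=1$.

For $0\le l\le n$, let $\Phi_l$ be the set of elements of $\Pi_{gs^l}$ whose value at $y$ is maximal. By (i), this value does not depend on $l$. Every $\gamma\in\Phi_0$ satisfies $\gamma(\alpha_s^\vee)=0$. Hence $\gamma-\alpha_i\notin\Phi_0$ for $i\in I_s$, and (H3) gives $(\gamma,\alpha_i)\le0$. By \eqref{forms}, all these products vanish, so $r_s\gamma=\gamma$. Moreover, $\gamma+Q_s^+$ meets $\Pi_g$ only in $\gamma$.

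Now (H1) and (H2) give $\Phi_0\subset\Phi_1\subset\Phi_0+Q_s^+$, with $\Phi_1=\Phi_0$ if $n\ge2$. Repeating the argument, we obtain
\[
\Phi_0\subset\Phi_n\subset\Phi_0+Q_s^+ .
\]
In particular, $(\beta,\alpha_i)$ is even for all $\beta\in\Phi_n$ and $i\in I_s$. Each $j\in I_t$ has $c_{i,j}=-1$ for some $i\in I_s$, so $\beta-\alpha_j\notin\Phi_n$. Applying (H3) to $gs^n$ and $t$, we get $(\beta,\alpha_j)\le0$. Therefore $\gamma(\alpha_t^\vee)\le0$ for every $\gamma\in\Phi_0$, as required.
\end{proof}

We shall minimize $h_g$ over a convex set on which all stabilizers are finite. Put
\[
\mathcal C=\sum_{s\in S}\R_{\ge0}\,\alpha_s^\vee,\qquad \X_0=D\cap(\rho-\mathcal C),\qquad \X=W\X_0 .
\]
We have $y-wy\in\mathcal C$ for all $y\in D$ and $w\in W$. Hence $\X=WD\cap\bigcap_ww(\rho-\mathcal C)$, and $\X$ is convex.

\begin{lemma}\label{domain}
If $y\in\X_0$, then $T=T(y)$ is spherical, and $y+\varepsilon\alpha_t^\vee\in\X$ for $t\in T$ and small $\varepsilon>0$.
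\end{lemma}

\begin{proof}
Write $y=\rho-\sum a_s\alpha_s^\vee$ with $a_s\ge0$. For $t\in T$ we get $\sum_{s\in T}b_{s,t}a_s\ge1$. So $a_t>0$, and $(b_{s,t})_{s,t\in T}$ is positive definite by Vinberg's criterion \cite[Chap.~4]{Kac}. Thus $T$ is spherical. Choose $v\in W_T$ such that $v\alpha_t^\vee$ is non-negative on $T$. This vector is a combination of the $\alpha_s^\vee$ with $s\in T$, so $y+\varepsilon v\alpha_t^\vee\in\X_0$ for small $\varepsilon$.
\end{proof}

For $g\in L$ and a reduced word $w=s_1\cdots s_n$, put $g_w=gs_1^{-1}\cdots s_n^{-1}\in L$. Lemma~\ref{local}(i) and induction on $n$ give
\begin{equation}\label{sheet}
h_g(wy)=h_{g_w}(y)\qquad(y\in D).
\end{equation}

\begin{lemma}\label{wellorder}
The minimum $\mu(g)$ of $h_g$ on $\X$ exists, and the set $\mu(L)$ is well ordered. If $gs\in L$, then $\mu(gs)\le\mu(g)$.
\end{lemma}

\begin{proof}
The function $h_g$ is the maximum of finitely many forms $\sum\tau_j\beta_j$ with $\beta_j\in Q^+$. It is non-negative on the polyhedron $\X_0$, so it has a minimum there. By Helly's theorem, a suitable choice of $|S|+1$ of the forms already gives the same minimum. This minimum is a non-decreasing function of the $q|I|(|S|+1)$ non-negative integer coefficients involved. By Dickson's lemma, the numbers $\min_{\X_0}h_g$ form a well-ordered set. The first two claims now follow from \eqref{sheet}. By Lemma~\ref{local}(i), $\mu(g)$ is attained at a point with $\theta_s\ge0$, and the last claim follows.
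\end{proof}

Let $\mu_0=\min\mu(L)$. A pair $(g,y)\in L\times\X_0$ is \emph{minimal} if $h_g(y)=\mu_0$. Let $\sim$ be the equivalence relation on minimal pairs generated by
\begin{itemize}
\item $(g,y)\sim(g',y')$ if $gA_{T(y)}=g'A_{T(y')}$;
\item $(g,y)\sim(g,y')$ if $T(y')\subset T(y)$.
\end{itemize}

\begin{proposition}\label{morse}
If $(g,y)$ and $(g',y')$ are minimal pairs and $g,g'$ are joined by a path in $L$, then $(g,y)\sim(g',y')$.
\end{proposition}

\begin{proof}
For $g\in L$ and $\theta=wy\in\X$, with $y\in\X_0$, put $C(g,\theta)=g_wA_{T(y)}$, and call $|T(y)|$ the \emph{rank} of $\theta$. If $w$ is shortest in $wW_{T(y)}$, then $g_{wv}=(g_w)_v$ for $v\in W_{T(y)}$. So this coset does not depend on the choice of $w$. The chambers containing $\theta$ cover a neighbourhood of it, whence
\begin{equation}\label{near}
C(g,\theta')\subset C(g,\theta)\qquad\text{for $\theta'$ near $\theta$.}
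\end{equation}
When $\theta_s\ge0$ we can choose $w$ with $\ell(sw)>\ell(w)$, and then $(gs)_{sw}=g_w$. Hence
\begin{equation}\label{edge}
C(gs,s\theta)=C(g,\theta)\qquad\text{if $gs\in L$ and $\theta_s\ge0$.}
\end{equation}

Fix $\lambda>\mu_0$ and put
\[
L^-=\{g\in L:\mu(g)<\lambda\},\qquad M(g)=\{\theta\in\X:h_g(\theta)\le\lambda\}.
\]
The sets $M(g)$ are convex. An element of $L$ which is above an element of $L^-$ belongs to $L^-$. So by Lemma~\ref{directed}, each set $C(g,\theta)\cap L^-$ is connected or empty. Call $\theta\in M(g)$ \emph{good} for $g$ if this set is non-empty, and \emph{bad} otherwise.

\emph{Step 1. If $g\in L^-$, then every $\theta\in M(g)$ is good, and $C(g,\theta)\cap L^-$ lies in the component of $g$ in $L^-$.}

By convexity, there are points of $\X$ arbitrarily near $\theta$ at which $h_g<\lambda$. One of them lies in a chamber $wD$ containing $\theta$. By \eqref{sheet}, $g_w\in C(g,\theta)\cap L^-$, and we have $g_w\preccurlyeq g$.

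\emph{Step 2. For every $g\in L$, goodness is locally constant on $M(g)$.}

Bad points form an open set by \eqref{near}. We show, by induction on the rank and for all $g$ at once, that a good point has a neighbourhood of good points. Replacing $g$ by a suitable $g_w$, we may assume that the good point is some $y\in\X_0$. Put $T=T(y)$, $C=gA_T$ and
\[
\mathcal N=\{z:\ (vz)_s>0\text{ for all }v\in W_T,\ s\notin T\},\qquad
\mathcal F=\{z:\ z_t=0\text{ for all }t\in T\}.
\]
The set $\mathcal N$ is a convex $W_T$-invariant neighbourhood of $y$, contained in $W_TD$. Points of $\X\cap\mathcal N$ outside $\mathcal F$ have smaller rank than $y$. By induction, for any $g'\in L$, goodness is constant along paths in $(\mathcal N\cap M(g'))\setminus\mathcal F$.

Suppose that $\mathcal N\cap M(g)$ contains a bad point $z$. As $y$ is good, Lemma~\ref{directed} provides $p\in A_T^+$ with $gp\in L^-$. Among all such triples $(g,z,p)$ with $g\in L\cap C$, choose one with $p$ as short as possible. By Step~1, $g\notin L^-$. So $p\ne1$, and $h_g=\lambda$ on $M(g)$.

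Let $s\in T$ be a prefix of $p$. By \eqref{edge} and the minimality of $p$, no bad point of $\mathcal N\cap M(g)$ has non-negative $s$-coordinate. Thus $z_s<0$, and the point $sz$, which lies in $\mathcal N\cap M(g)$ by Lemma~\ref{local}(i), is good. Hence the segment $[z,sz]$ meets $\mathcal F$, necessarily at its midpoint $x\in\X_0$. So
\[
z=x-c\,\alpha_s^\vee,\qquad sz=x+c\,\alpha_s^\vee,\qquad c>0 .
\]
In particular $z_t\ge0$ for $t\in T\setminus\{s\}$, and $s$ is the only letter which is a prefix of $p$. This leaves two cases.

\begin{itemize}
\item[(a)] Suppose that $p=s^n$. Near $z$ we have $h_{gs}=h_g\circ s$. So $z$ is a local minimum of $h_{gs}$ on $\X$, and hence a global one. Thus $gs\notin L^-$ and $z\in M(gs)$. If $n\ge2$, then $sz\in M(gs)$ as well and the argument can be repeated. We find $gs^n\notin L^-$, a contradiction.

\item[(b)] Suppose that $p$ has a prefix $s^nt$ with $n\ge1$, $t\in T$ and $m_{s,t}\ge3$. By Lemmas~\ref{local}(ii) and~\ref{domain}, the point $z'=x+\varepsilon\alpha_t^\vee$ lies in $\mathcal N\cap M(g)$ for small $\varepsilon>0$. The restrictions of $\alpha_s^\vee$ and $\alpha_t^\vee$ to $T$ are linearly independent. So the path $[z,z']\cup[z',sz]$ avoids $\mathcal F$, although it joins a bad point to a good one. This is again a contradiction.
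\end{itemize}

\emph{Step 3. Two elements of $L^-$ joined by a path on which $\mu\le\lambda$ are joined in $L^-$.}

For each edge $\{g,gs\}$ of the path, $M(g)$ contains a point $\theta$ with $\theta_s\ge0$. Then $s\theta\in M(gs)$, and the two points define the same coset by \eqref{edge}. By Steps~1 and~2, all points of all the sets $M(g)$ along the path are good. The component of $L^-$ containing $C(g,\theta)\cap L^-$ is locally constant in $\theta$ by \eqref{near}. It is therefore the same throughout the path, and by Step~1 it contains both ends.

\emph{Conclusion.} By Lemma~\ref{wellorder}, we can join the given $g,g'$ by a path in $L$ on which the maximum of $\mu$ is least possible. By Step~3, this maximum is $\mu_0$. For a vertex $f$ of this path and a point $\theta=wx$, with $x\in\X_0$ and $h_f(\theta)=\mu_0$, the pair $(f_w,x)$ is minimal. Its class depends only on $C(f,\theta)$, and it is locally constant in $\theta$ by the second rule defining $\sim$. As in Step~3, this class is the same throughout the path.
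\end{proof}

\section{The Property $\star$}\label{s:star}

We first show that the following property reduces Theorem~\ref{main} to the spherical case. We then prove that every Artin-Tits group satisfies it.

\begin{definition}
Let $W'$ be a Coxeter group of finite rank. The pair $(A_S,W')$ has \emph{Property~$\star$} if $A_S$ acts by type-preserving automorphisms on a building of type $W'$, so that the stabilizer of each spherical residue is contained in a parabolic subgroup of spherical type.
\end{definition}

\begin{proposition}\label{suffices}
If $(A_S,W')$ has Property $\star$ and $\asdim A_T\le n$ for every spherical $T$, then $\asdim A_S\le\asdim W'+n$.
\end{proposition}

A related statement for complexes of groups appears in \cite{Bel}. Our proof relies on the results below, in which buildings need not be locally finite.

\begin{theorem}\label{known}
\begin{itemize}
\item[(i)] \textup{\cite[Chap.~18]{Dav}, \cite{DS}} The Davis realization of a building of type $W'$ is a \textup{CAT(0)} simplicial complex whose vertices are the spherical residues. Its apartments are convex and locally finite, and its asymptotic dimension is $\asdim W'$.
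\item[(ii)] \textup{\cite{BD01}} A finite union of subspaces with $\asdim\le n$ has $\asdim\le n$. The same holds for a union $Y=\bigcup Y_\alpha$ if $\asdim Y_\alpha\le n$ uniformly and, for each $r$, there is $Y^r\subset Y$ with $\asdim Y^r\le n$ such that the sets $Y_\alpha\setminus Y^r$ are at mutual distance more than $r$.
\item[(iii)] \textup{\cite{BD06}} Let a finitely generated group $\Gamma$ act by isometries on a metric space $\mathcal B$, and let $x_0\in\mathcal B$. If $\asdim\{g:d(x_0,gx_0)\le R\}\le n$ for all $R$, then $\asdim\Gamma\le\asdim\mathcal B+n$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{suffices}]
Let $\mathcal B$ be the Davis realization and let $x_0$ be the vertex given by a chamber. Retraction onto an apartment, centred at this chamber, preserves distances from $x_0$. So the distances from $x_0$ to closed simplices form a sequence $0=\lambda_0<\lambda_1<\cdots$ with no accumulation point. For a simplex $\sigma$, put
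\[
Q(\sigma,j)=\{g\in A:\ d(x_0,g\sigma)\le\lambda_j\},\qquad Q(\sigma,-1)=\emptyset .
\]
By Theorem~\ref{known}(iii), it suffices to prove that $\asdim Q(\sigma,j)\le n$. We do this by induction on $j$, for all $\sigma$ at once.

Let $p(g)$ be the point of $g\sigma$ closest to $x_0$. For a face $\sigma_0$ of $\sigma$, let $Y$ be the set of those $g$ for which $d(x_0,p(g))=\lambda_j$ and $p(g)$ is interior to $g\sigma_0$. The set $Q(\sigma,j)$ is the union of $Q(\sigma,j-1)$ and finitely many sets of this form. Each fibre of $p$ on $Y$ lies in a left coset of $\Stab(\sigma_0)$. By Property~$\star$, these fibres have $\asdim\le n$ uniformly.

Fix $r$. Any two simplices lie in a common apartment. So there is a finite subcomplex $F_r$ containing all geodesics from $\sigma$ to $b\sigma$, for all $b\in A$ of length at most $r$. Suppose that $g,g'\in Y$ are at distance at most $r$ and that $p(g)\ne p(g')$. The midpoint of $[p(g),p(g')]$ lies in $gF_r$, and by the CAT(0) inequality its distance from $x_0$ is less than $\lambda_j$. Therefore $g$ belongs to
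\[
Y^r=Y\cap\bigcup_{\sigma'\subset F_r}Q(\sigma',j-1).
\]
By induction $\asdim Y^r\le n$, and Theorem~\ref{known}(ii) gives $\asdim Y\le n$.
\end{proof}

To verify Property~$\star$, we return to the representation $V_K$.

\begin{proposition}\label{stab}
The stabilizer in $A$ of any non-zero finite-dimensional subspace $E\subset V_K$ is contained in a parabolic subgroup of spherical type.
\end{proposition}

We will enlarge $E$, without shrinking its stabilizer, until $L_0(E)$ is non-empty. The parabolic subgroup can then be read off $L_0(E)$.

Fix $E$ and $k\ge1$, and write $\partial_\xi=\partial^k_\xi$. For $g\in L_k(E)$ and $\xi\in\n$, let
\[
\nabla_g(\xi)\in\mathrm{Hom}_K(E_g,V_K/E_g)
\]
be the map induced by $\partial_\xi$. Its matrix is obtained by applying $\partial_\xi$ to the entries of $E_g$, so $\nabla_g$ vanishes on all but finitely many root spaces.

For $j\ge0$, let $\Pi_g^j$ be the set of sums $\gamma_1+\dots+\gamma_l$, with $0\le l\le j$, for which there are root vectors $\xi_1\in\n_{\gamma_1},\dots,\xi_l\in\n_{\gamma_l}$ whose images under $\nabla_g$ are linearly independent over $K$. Equivalently, $\gamma\in\Pi_g^j$ if for some $l\le j$ the exterior power $\wedge\nabla_g$ is non-zero on the weight space of weight $\gamma$ of $\wedge^l\n$.

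\begin{lemma}\label{system}
Each $\Pi^j$ is a weight system on $L_k(E)$.
\end{lemma}

\begin{proof}
Let $gs\in L_k(E)$, so that $E_g=sE_{gs}$. As $k\ge1$, the subspace $E_g$ is defined over $sK_{\le k}$. Hence $\nabla_g(e_i)=0$ for $i\in I_s$, and $\Pi_g^j$ can be computed in $\wedge\n^s$.

Write $\pi_su_k=\exp(\sum_{i\in I_s}a_ie_i)$. The $a_i$ are algebraically independent over $sK_{\le k}$. For $\xi\in\n^s$, formula \eqref{subst} gives
\[
\partial_\xi(sv)=\sum_{\mathbf m}\frac{a^{\mathbf m}}{\mathbf m!}\;s\big(\partial_{n_se^{\mathbf m}\xi}\,v\big)\qquad(v\in V\otimes K_{\le k}).
\]
Here $\mathbf m$ runs over the multi-indices on $I_s$, and $n_s$ and $e^{\mathbf m}=\prod e_i^{m_i}$ act through the adjoint representation. Taking exterior powers and comparing coefficients, we obtain, for $\zeta\in\wedge^l\n^s$,
\begin{equation}\label{transport}
\wedge\nabla_g(\zeta)\ne0\iff\wedge\nabla_{gs}(n_se^{\mathbf m}\zeta)\ne0\ \text{ for some }\mathbf m .
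\end{equation}

For (H1), take a list of root vectors realizing an element of $\Pi^j_{gs}$, and delete those of weight $\alpha_i$ with $i\in I_s$. There are none if $gs^2\in L_k(E)$. Write the product of the remaining vectors as $n_s\zeta$ and apply \eqref{transport} with $\mathbf m=0$.

For (H2), let $\zeta$ have weight $\gamma$ and satisfy \eqref{transport} with the multi-index $\mathbf m$. Then $e^{\mathbf m}\zeta$ satisfies it with the multi-index $0$, so its weight lies in $\Pi^j_g\cap r_s\Pi^j_{gs}$.

For (H3), suppose in addition that $c=(\gamma,\alpha_i)>0$. The copy of $\mathfrak{sl}_2$ indexed by $i$ acts locally finitely on $\wedge\n^s$, so $\zeta=e_i^c\zeta'$ for a weight vector $\zeta'$ of the same exterior degree. By \eqref{transport}, $\wedge\nabla_g$ is non-zero on each of $\zeta',e_i\zeta',\dots,e_i^c\zeta'$.
\end{proof}

For spherical $T$, let $\rk(g,T)$ be the dimension of the $K$-span of $\nabla_g(\n^T)$. For $y\in\X_0$, the roots of $\n$ which are positive at $y$ are exactly those of $\n^{T(y)}$. Since an independent list can be extended to a basis, we have, for $j\ge1$,
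\begin{equation}\label{rank}
h_g^j(y)>h_g^{j-1}(y)\iff j\le\rk(g,T(y)).
\end{equation}

Let $F_T$ be the field generated by $K_{\le k-1}$ and the coordinates of all the $\pi_Tu_l$, $l\in\Z$. Let $[E]_T$ be the smallest subspace which contains $E$ and is defined over $F_T$. It is finite-dimensional, because $E\subset V'\otimes K$ for some finite-dimensional $V'\subset V$. By \eqref{subst}, the group $A_T$ preserves $V\otimes F_T$. Consequently
\[
E^C=g\,[E_g]_T
\]
depends only on the coset $C=gA_T$. Moreover $bE^C=E^{bC}$ for $b\in\Stab(E)$.

\begin{lemma}\label{closure}
Let $g\in L_k(E)$ and let $T'\subset T$ be spherical.
\begin{itemize}
\item[(i)] We have $g\Delta_T^{-1}\in L_{k-1}(E^{gA_T})$.
\item[(ii)] If $\rk(g,T)=0$, then $E^{gA_T}=E$.
\item[(iii)] If $\rk(g,T)=\rk(g,T')$, then $E^{gA_T}=E^{gA_{T'}}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $g=1$. A subspace is defined over $F_T$ if and only if it is preserved by all $\partial^l_\xi$ with $l\ge k$ and $\xi\in\n^T$. Since $E$ is defined over $K_{\le k}$, it follows that $[E]_T$ is the closure of $E$ under the $\partial_\xi$ with $\xi\in\n^T$. This proves (ii). It also shows that the entries of $[E]_T$ depend only on $\pi_Tu_k$ and on the $u_l$ with $l<k$. By \eqref{subst}, and because $k\ge1$, the subspace $\Delta_T[E]_T$ is defined over $K_{\le k-1}$. This proves (i).

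For (iii), the inclusion $[E]_T\subset[E]_{T'}$ is clear. Let $F$ be the field generated over $F_{T'}$ by the entries of $E$, and let $\mathcal D$ be the space of derivations of $F$ which vanish on $F_{T'}$. The space $\mathcal D\otimes_FK$ of derivations with values in $K$ is spanned by the $\partial_\xi|_F$ with $\xi\in\n^{T'}$. Its dimension is thus $\rk(1,T')$. By hypothesis, it is already spanned by the $\partial_\xi|_F$ with $\xi\in\n^T$.

It follows that $\mathcal D$ preserves $[E]_T\cap(V\otimes F)$. The $K$-span of this intersection is then preserved by every $\partial_\xi$ with $\xi\in\n^{T'}$. It contains $E$, so it contains $[E]_{T'}$.
\end{proof}

\begin{lemma}\label{connected}
For every subspace $E$ and every $k\ge0$, the set $L_k(E)$ is connected or empty.
\end{lemma}

\begin{proof}
Any finite path lies in some $L_k(E)$. So it suffices to show, for $k\ge1$, that two elements $g,g'\in L_{k-1}(E)$ which are joined in $L_k(E)$ are joined in $L_{k-1}(E)$.

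Apply Section~\ref{s:heights} to $L_k(E)$ with $h=h^1$. As $\nabla_g$ and $\nabla_{g'}$ vanish, we have $\mu_0=0$, and the pairs $(g,\rho)$ and $(g',\rho)$ are minimal. They are equivalent by Proposition~\ref{morse}. For any minimal pair $(f,y)$, \eqref{rank} gives $\rk(f,T(y))=0$. By Lemma~\ref{closure}, the coset $fA_{T(y)}$ meets $L_{k-1}(E)$, and the intersection is connected by Lemma~\ref{directed}. The component of $L_{k-1}(E)$ containing this intersection is unchanged by both rules defining $\sim$. So $g$ and $g'$ lie in the same component.
\end{proof}

\begin{lemma}\label{descent}
If $k\ge1$ and $L_k(E)\ne\emptyset$, there is a subspace $E'$ such that $\Stab(E)\subset\Stab(E')$ and $L_{k-1}(E')\ne\emptyset$.
\end{lemma}

\begin{proof}
Pick $g_0\in L_k(E)$ and put $c=h^1_{g_0}(\rho)+1$. For $y\in\X_0$, the set $T(y)$ is spherical, so only finitely many positive roots satisfy $\gamma(y)\le c$. A positive root attains its minimum on the polyhedron $\X_0$ at one of finitely many vertices. Hence there is $q\ge1$ such that, for all $g\in L_k(E)$ and $y\in\X_0$,
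\[
h_g^1(y)\le c\ \Longrightarrow\ \rk(g,T(y))\le q .
\]
Choose positive numbers $\tau_1=1,\tau_2,\dots,\tau_q$ which are linearly independent over the real algebraic numbers, with $\tau_2,\dots,\tau_q$ so small that $h=\sum\tau_jh^j$ satisfies $h_{g_0}(\rho)\le c$. Then $\mu_0\le c$, so every minimal pair has $\rk(g,T(y))\le q$.

Fix $g$ and consider the convex set $M=\{y\in\X_0:h_g(y)=\mu_0\}$. Subdivide $\X_0$ into finitely many polyhedra, defined over the real algebraic numbers, on each of which $h^1_g,\dots,h_g^q$ are linear. Then $M$ is a union of faces of these polyhedra. The direction space of such a face is spanned by algebraic vectors. Along such a vector, the slopes $\ell_j$ of the $h^j_g$ are algebraic and satisfy $\sum\tau_j\ell_j=0$, so they all vanish. Thus each $h_g^j$ with $j\le q$ is constant on $M$. By \eqref{rank}, so is $\rk(g,T(y))$.

By Lemma~\ref{closure}(iii), the subspace $E^{gA_{T(y)}}$ depends only on the class of the minimal pair $(g,y)$. By Lemma~\ref{connected} and Proposition~\ref{morse} there is just one class, so we obtain a single subspace $E'$. The group $\Stab(E)$ permutes the minimal pairs, and therefore preserves $E'$. Finally, $L_{k-1}(E')\ne\emptyset$ by Lemma~\ref{closure}(i).
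\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
By Lemma~\ref{descent}, we may assume that $L=L_0(E)$ is non-empty. For $g\in L$, let $V(g)$ be the smallest complex subspace of $V$ with $E_g\subset V(g)\otimes K$, and let $\mathcal M(g)$ be the $\mathfrak b$-module it generates. This module is finite-dimensional and contains the highest weight line. Put
\[
T_g=\{s\in S:\ f_i\mathcal M(g)\subset\mathcal M(g)\text{ for all }i\in I_s\}.
\]
The finite set of weights of $\mathcal M(g)$ is invariant under $\hW_{I_{T_g}}$ and contains a regular weight. So $T_g$ is spherical.

Let $gs\in L$. We have $E_g=sE_{gs}$ and $Z_s(u_0)^{-1}=\exp(\sum_{i\in I_s}a_if_i)\,n_s^{-1}$, where the $a_i$ are algebraically independent over $sK_{\le0}$. Comparing coefficients gives
\[
V(g)=\C[f_i:i\in I_s]\;n_s^{-1}V(gs).
\]
By the Poincar\'e-Birkhoff-Witt theorem, $\mathcal M(g)$ is then preserved by these $f_i$, and hence by $n_s$. We conclude that
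\begin{equation}\label{up}
gs\in L\ \Longrightarrow\ s\in T_g\ \text{ and }\ \mathcal M(gs)\subset\mathcal M(g).
\end{equation}

We claim that two elements $g_1,g_2\in L$ with a common lower bound $g$ have a common upper bound in $L$. We use induction on $\dim\mathcal M(g)$. For $l=1,2$, follow a positive path from $g$ to $g_l$. Let $p_l$ be its first vertex at which $\mathcal M$ becomes smaller, or $p_l=g_l$ if there is none. By \eqref{up}, both $p_1$ and $p_2$ lie in $gA_{T_g}$, so they have a common upper bound in $L$ by Lemma~\ref{directed}. Now any element of $L$ above $p_l$ has a common upper bound with $g_l$ in $L$. Indeed, this is trivial if $p_l=g_l$, and it holds by induction otherwise. Applying this for $l=1$ and then for $l=2$ proves the claim.

Since $L$ is connected, the claim and induction along a path show that any two elements of $L$ have a common upper bound in $L$. Choose $g\in L$ with $\dim\mathcal M(g)$ minimal, and put $T=T_g$. By \eqref{up}, every element of $L$ above $g$ lies in $gA_T$. For $b\in\Stab(E)$ we have $\mathcal M(bg)=\mathcal M(g)$, so every element of $L$ above $bg$ lies in $bgA_T$. These two cosets therefore meet, and $b\in gA_Tg^{-1}$.
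\end{proof}

\begin{proof}[Proof of Theorem~\ref{building}]
Let $G\subset GL(V_K)$ be generated by the elements $\exp(ae_i)$ and $\exp(af_i)$, with $a\in K$ and $i\in I$, and let $v\in V$ be a highest weight vector. The Kac-Moody group $G$ has a $BN$-pair with Weyl group $\hW$, in which $B$ is the stabilizer of the line $Kv$ \cite{PK}. The chambers of its building are the lines $\gamma Kv$, $\gamma\in G$. The $i$-panel of $\gamma Kv$ consists of the lines in $\gamma(Kv+Kf_iv)$.

Each element of $A$ acts on $V_K$ as a $\C$-automorphism of $K$ followed by an element of $G$. Both kinds of map permute the chambers and the $i$-panels. So $A$ acts on the building, preserving types.

The lines in a spherical residue span a finite-dimensional subspace, because $V$ is integrable. By Proposition~\ref{stab}, the stabilizer of the residue lies in a parabolic subgroup of spherical type. Conversely, for spherical $T$, the group $A_T$ preserves the residue of type $I_T$ containing $Kv$, which is spherical.
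\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

\subsection{Spherical case}

Let $S$ be spherical. Then $N=\dim U$ is the number of reflections of $\hW$. Choose coordinates $x_{1,k},\dots,x_{N,k}$ for $u_k$, in the same way for all $k$. We adapt to lattices of differential forms the retraction argument of \cite{DS}.

Let $\Omega=\bigoplus_{j,k}K\,dx_{j,k}$. The shift $\phi:x_{j,k}\mapsto x_{j,k+1}$ commutes with the action of $A$ on $K$, and both act semilinearly on $\Omega$. For $g\in A$, let $\Lambda_g$ be the $K$-span of the $df$ with $f\in gK_{\le0}$. By \eqref{fields},
\begin{equation}\label{lattices}
\phi^{-1}\Lambda_g=\Lambda_{g\Delta_S}\subset\Lambda_{gs}\subset\Lambda_g .
\end{equation}

\begin{lemma}\label{positive}
If $\Lambda_g\subset\Lambda_{g'}$, then $g'\preccurlyeq g$.
\end{lemma}

\begin{proof}
We may assume $g'=1$, and then $gK_{\le0}\subset K_{\le0}$. By \eqref{fields}, the set $\{b\in A:gK_{\le0}\subset bK_{\le0}\}$ is saturated. It contains $1$ and $g$, but no element $gs$. Lemma~\ref{directed} gives $1\preccurlyeq g$.
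\end{proof}

Let $\Omega_j$ be the span of the $dx_{l,k}$ with $l\le j$, and put $\Lambda_g^j=\Lambda_g\cap\Omega_j$. By \eqref{lattices}, the image of $\Lambda_g^j$ in $\Omega_j/\Omega_{j-1}$ is stable under $\phi^{-1}$. It contains $dx_{j,k}$ for $k\ll0$ and involves no $dx_{j,k}$ with $k\gg0$. Hence it is the span of the $dx_{j,k}$ with $k\le\nu_j(g)$, for some integer $\nu_j(g)$. We have $\nu_j(g)-\nu_j(gs)\in\{0,1\}$, so $\nu=(\nu_1,\dots,\nu_N):A\to\Z^N$ is $1$-Lipschitz for the sup norm.

\begin{lemma}\label{light}
If $Y\subset A$ is connected and $\nu(Y)$ has diameter at most $R\in\mathbb N$, then the diameter of $Y$ is bounded in terms of $R$.
\end{lemma}

\begin{proof}
Fix $g_0\in Y$ and put $M=N(2R+1)+R$. For $g\in Y$, define
\[
p_j(g)=\nu_j(g_0)-\nu_j(g)-j(2R+1),\qquad \Lambda'_g=\sum_{j=1}^N\phi^{p_j(g)}\Lambda_g^j .
\]
For $g,g'\in Y$ we have $-M\le p_j(g)<0$, and $p_j(g)<p_{j-1}(g')$ when $j\ge2$. It follows that $\Lambda'_g\cap\Omega_j$ is the sum of the first $j$ terms. Its image in $\Omega_j/\Omega_{j-1}$ is therefore independent of $g$.

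Let $g,gs\in Y$. We check that each term of $\Lambda'_g$ lies in $\Lambda'_{gs}$. If $\nu_j(gs)=\nu_j(g)-1$, this follows from $\phi^{-1}\Lambda_g^j\subset\Lambda^j_{gs}$. If $\nu_j(gs)=\nu_j(g)$, it follows from
\[
\Lambda_g^j=\Lambda^j_{gs}+\Lambda_g^{j-1}\subset\Lambda^j_{gs}+\phi\Lambda^{j-1}_{gs}.
\]
Thus $\Lambda'_g\subset\Lambda'_{gs}$, and the two spaces are equal because they have the same graded pieces.

So $\Lambda'_g$ is constant on $Y$. For $g,g'\in Y$ we get $\phi^{-M}\Lambda_g\subset\Lambda'_g=\Lambda'_{g'}\subset\Lambda_{g'}$, and Lemma~\ref{positive} gives $g'\preccurlyeq g\Delta_S^M$. By symmetry, both $g'^{-1}g\Delta_S^M$ and $g^{-1}g'\Delta_S^M$ are positive. Their lengths add up to the length of $\Delta_S^{2M}$, which bounds the distance from $g$ to $g'$.
\end{proof}

Given $r$, cover $\Z^N$ by $N+1$ families of uniformly bounded sets, so that sets of the same family are at distance more than $r$. Pull this cover back by $\nu$, and split each preimage into its classes for the equivalence relation generated by $d(g,g')\le r$. The $r$-neighbourhood of a class is connected and has uniformly bounded image under $\nu$. By Lemma~\ref{light}, the classes are uniformly bounded. Hence $\asdim A\le N$, which is the first part of Theorem~\ref{main}.

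\subsection{General case}

Let $S$ be arbitrary. By Theorem~\ref{building}, the pair $(A_S,\hW)$ has Property~$\star$, so Proposition~\ref{suffices} gives the inequality in the second part of Theorem~\ref{main}. The term $\asdim\hW$ is finite by \cite{DJ}. Each of the finitely many terms $\asdim A_T$ is finite by the spherical case. Theorem~\ref{main} follows. \hfill$\square$

\begin{remark}
According to the preprint \cite{OAa}, the group $A_S$ has a finite classifying space. Together with Theorem~\ref{main} and \cite{Bar}, this implies that the assembly map $H_*(BA_S;\mathbf K_R)\to K_*(R[A_S])$ in algebraic $K$-theory is split injective for every ring $R$.
\end{remark}

\end{document}
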